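\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\def\id{\operatorname{id}}
\def\Hom{\operatorname{Hom}}
\def\tr{\operatorname{tr}}
\def\ev{\operatorname{ev}}
\def\coev{\operatorname{coev}}
\def\Vect{\operatorname{Vec}}
\def\PSL{\operatorname{PSL}}
\def\SL{\operatorname{SL}}
\def\one{\mathbf{1}}
\def\Z{\mathcal{Z}}
\def\B{\mathcal{B}}
\def\C{\mathcal{C}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Twisted traces and quasi-quantum groups]{Twisted traces and finite quasi-quantum groups with the Chevalley property}
\author{Claude}
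\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a necessary condition for finite dimension which applies to Nichols algebras over every cosemisimple coquasi-Hopf algebra, and more generally in every pseudo-unitary braided fusion category: a finite Nichols algebra has no twisted trace of positive degree. Each degree gives a linear-algebraic test on a braid group representation. We deduce that a self-dual simple object with finite Nichols algebra has twist $-1$ or $\pm\sqrt{-1}$, and that a symplectic one of twist $-1$ generates an exterior algebra. For pointed categories we obtain restrictions on the support that do not depend on the associator. As an application, a finite pointed tensor category is semisimple if its group of invertible objects is a simple group $\PSL_2(\ell)$, or a simple group of Lie type whose characteristic is large compared with its rank.
\end{abstract}

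\maketitle
\tableofcontents

\section{Introduction}
Finite tensor categories whose objects have integer Frobenius-Perron dimensions are the comodule categories of finite-dimensional coquasi-Hopf algebras \cite{EO04}. Such a category has the Chevalley property when tensor products of simple objects are semisimple, that is, when the coradical $H_0$ of the coquasi-Hopf algebra $H$ is a coquasi-Hopf subalgebra. To first order, $H$ is then described by a Yetter-Drinfeld module $V$ over $H_0$.

Yu \cite{Yu26} recently developed a quiver theory for these algebras. Every $V$ gives a generalized Hopf quiver, whose modified generalized path coalgebra is a coquasi-Hopf algebra, and $\operatorname{gr}H$ embeds in one of these. The shape of the quiver detects finite representation type. It does not tell which $V$ come from a finite-dimensional $H$. This is the basic question of the classification, and it asks when the Nichols algebra $\B(V)$ is finite-dimensional.

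Most of what is known concerns group algebras. Heckenberger \cite{Hec09} solved the diagonal case, and Heckenberger and Vendramin \cite{HV17} treated sums of two simple modules. Andruskiewitsch, Heckenberger and Vendramin \cite{AHV} treated simple modules over solvable groups, and the transpositions of $S_n$, $n\geq6$, were excluded in \cite{AAHLRV26}. Andruskiewitsch and Carnovale \cite{AC26} showed that the simple Chevalley groups support no finite-dimensional Nichols algebra, leaving open $\PSL_2(\ell)$ with $\ell\equiv3\pmod4$. The Steinberg groups are also left open there. With a nontrivial associator, there are classifications over abelian groups \cite{HLYY20,HLYY26} and for sums of two simple modules \cite{Li26}.

The reflection theory of \cite{AHS10} works over general coradicals, but it needs at least two simple summands. Simple modules over groups are usually handled through subracks or reduction modulo a prime. These devices have no evident counterpart over other fusion categories, and they say little about conjugacy classes that lie in few subgroups.

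In this paper we give a test that needs neither a decomposition of $V$ nor a group. Let $V$ be an object of a pseudo-unitary braided fusion category on which the ribbon twist is a scalar $q$. We prove that if $\B(V)$ is finite, then every element of positive degree is a sum of twisted commutators
\[
vb-q\,m\,c(v\otimes b),\qquad v\in V,\ b\in\B(V);
\]
see Theorem \ref{thm:main}. Low degrees already give strong conclusions. A self-dual simple $V$ must have $q^4=1$. It has $q=-1$ if it is orthogonal, and its braiding is a symmetry if it is symplectic with $q=-1$; see Theorem \ref{thm:selfdual}. This rules out all finite Nichols algebras in, for instance, the center of the Haagerup category.

We then turn to pointed categories with an arbitrary associator. If three elements of the support of a simple $V$ have product $1$, then they generate a group whose center has index at most $12$; see Theorem \ref{thm:support}. With two companion statements, this shows that the simple groups $\PSL_2(\ell)$, and the simple groups of Lie type of bounded rank in large characteristic, support no finite Nichols algebra for any $3$-cocycle; see Theorems \ref{thm:psl2} and \ref{thm:lie}. The same holds for every fusion category Morita equivalent to one of these pointed categories; see Corollary \ref{cor:final}. We do not obtain a complete classification. What remains is described in Subsection \ref{sub:remarks}.

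The operator used in Theorem \ref{thm:main} is the Shapovalov map of a Verma module over the double, at the Steinberg weight. Such modules were studied in \cite{HY10} for diagonal type and in \cite{PV16} over groups. The existence of a simple projective object in a factorizable pivotal category is due to Gainutdinov and Runkel \cite{GR20}. Our computation in the top degree is a braided form of Radford's trace formula \cite{Rad94}. Hurwitz orbits of triples were used in \cite{GHV11,HLV15}, under an assumption on the Hilbert series that is not needed here.

The paper is arranged as follows. Section \ref{sec2} fixes the notation. Section \ref{sec3} proves the criterion. Section \ref{sec4} works it out in degrees at most four and treats self-dual objects. Section \ref{sec5} contains the applications to finite integral tensor categories.

\section{Tensor categories and Nichols algebras}\label{sec2}
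We work over $\mathbb C$ and suppress associativity constraints. Our reference for tensor categories is \cite{EGNO15}.

\subsection{Braid operators}
Let $\Z$ be a pseudo-unitary braided fusion category, with braiding $c$. We give it the spherical structure for which nonzero objects have positive dimension. The corresponding twist satisfies $\theta_{X\otimes Y}=c_{Y,X}c_{X,Y}(\theta_X\otimes\theta_Y)$. For $g\in\operatorname{End}(Y)$ we have
\begin{equation}\label{eq:curl}
\ev_Y\,c_{Y^*,Y}^{-1}\,(g\otimes\id)\,\coev_Y=\tr(\theta_Yg).
\end{equation}

Let $V\neq0$ be an object with $\theta_V=q\id$, for example a simple object. The generators $c_1,\dots,c_{n-1}$ of the braid group $\mathbb B_n$ act on $V^{\otimes n}$, and hence on $\Hom(U,V^{\otimes n})$ for every object $U$. Put $\delta_n=c_{n-1}\cdots c_1=c_{V,V^{\otimes(n-1)}}$, and let $w_n$ be the positive half twist. On $V^{\otimes n}$,
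\begin{equation}\label{eq:twist}
\delta_n^n=w_n^2=q^{-n}\theta .
\end{equation}
In particular each $c_i$ acts semisimply. In any $\mathbb B_n$-module we write $R_i=\ker(1+c_i)$.

\subsection{Nichols algebras}
For $\sigma\in S_n$ let $T_\sigma\in\mathbb B_n$ be the lift of a reduced word. For $J\subseteq\{1,\dots,n-1\}$ let $\Omega_J$ be the sum of the $T_\sigma$ over the parabolic subgroup of type $J$. The full sum is the quantum symmetrizer $\Omega_n$. The Nichols algebra is the graded Hopf algebra
\[
\B(V)=\bigoplus_{n\geq0}V^{\otimes n}/\ker\Omega_n .
\]
It is \emph{finite} if almost all of its components vanish. Its antipode $S$ is induced in degree $n$ by $(-1)^nw_n$, so that
\begin{equation}\label{eq:S2}
S^2=q^{-n}\theta\quad\text{in degree }n .
\end{equation}

The next lemma rests on a classical identity of Solomon \cite{Sol66}; see \cite{DKKT97} for its use with symmetrizers.

\begin{lemma}\label{lem:solomon}
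Let $M$ be a finite-dimensional $\mathbb B_n$-module, $n\geq2$, and let $I$ be the sum of the $\ker\Omega_J$ over all proper subsets $J$. Then $I\subseteq\ker\Omega_n$, both spaces are stable under $w_n$, and
\[
(w_n+(-1)^n)\ker\Omega_n\subseteq I .
\]
In particular $\ker\Omega_n=I$ if $w_n+(-1)^n$ is invertible.
\end{lemma}
\begin{proof}
Conjugation by $w_n$ exchanges $c_i$ and $c_{n-i}$, which gives the stability. The two coset decompositions give $\Omega_n=X_J\Omega_J=\Omega_JY_J$, where $Y_J$ is the sum of the $T_\sigma$ such that $\sigma$ has no left descent in $J$. The first equality gives $I\subseteq\ker\Omega_n$, and the second gives $Y_J\ker\Omega_n\subseteq\ker\Omega_J$. By inclusion-exclusion, $\sum_J(-1)^{|J|}Y_J=w_n$. The term of the full set is $(-1)^{n-1}$, and the claim follows.
\end{proof}

\subsection{Coquasi-Hopf algebras with the dual Chevalley property}
\begin{lemma}\label{lem:reduction}
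Let $\C$ be a non-semisimple finite integral tensor category with the Chevalley property, and let $\C_0$ be its subcategory of semisimple objects. Then the center of $\C_0$ is pseudo-unitary. Up to reversing its braiding, it contains a simple object with finite Nichols algebra.
\end{lemma}
\begin{proof}
The first claim is \cite[Propositions 8.23 and 8.24]{ENO05}. By \cite[Proposition 2.6]{EO04}, $\C$ is the comodule category of a finite-dimensional coquasi-Hopf algebra $H$ with the dual Chevalley property. By \cite[Section 6]{AP13}, $\operatorname{gr}H=R\#H_0$ for a coradically graded connected Hopf algebra $R$ in the category of Yetter-Drinfeld modules over $H_0$. The component $R^1$ is nonzero, and each simple subobject of it generates its Nichols algebra inside $R$.
\end{proof}

\section{The twisted trace criterion}\label{sec3}
In Sections \ref{sec3} and \ref{sec4} we assume that $\theta_V=q\id$ and that $B=\B(V)=\bigoplus_{n=0}^NB^n$ is finite, with $L=B^N\neq0$.

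\subsection{The top degree}
Let $\pi:B\to L$ be the projection, and let $m,\Delta,\eta,\varepsilon$ be the structure maps of $B$. Put $e=(S\otimes\id)\Delta|_L$, and let $e_n:L\to B^n\otimes B^{N-n}$ be its components.

\begin{lemma}\label{lem:snake}
For $0\leq n\leq N$ we have $(\id\otimes\pi m)(e_n\otimes\id_{B^n})=c_{L,B^n}$.
\end{lemma}
\begin{proof}
For degree reasons $(\id\otimes\pi)\Delta=\eta\otimes\pi$. Using this, the multiplicativity of $\Delta$ and the antipode axiom, we obtain on $B\otimes B$
\begin{align*}
(\id\otimes\pi m)\bigl((S\otimes\id)\Delta\otimes\id\bigr)
&=(m\otimes\pi)(S\otimes\Delta m)(\Delta\otimes\id)\\
&=(\id\otimes\pi m)(c\otimes\id)(\id\otimes\Delta).
\end{align*}
On $L\otimes B$ the multiplication equals $\id\otimes\varepsilon$, so the last expression restricts to $c_{L,B}$.
\end{proof}

Let $\kappa$ be the automorphism of $B$ which is $q^n$ on $B^n$, and define
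\[
\Phi=m(\id\otimes S\kappa)\Delta:B\to B .
\]

\begin{lemma}\label{lem:top}
On $L$ we have $\Phi=q^N(\dim B)\,S$. In particular $\Phi|_L$ is invertible.
\end{lemma}
\begin{proof}
Since $S^{-1}m=mc^{-1}(S^{-1}\otimes S^{-1})$, we have
\[
S^{-1}\Phi|_L=\sum_{n=0}^Nq^{N-n}\,m\,c^{-1}(S^{-2}\otimes\id)\,e_n .
\]
Fix $n$ and put $Y=B^n$, $X=B^{N-n}$. By adjunction, $e_n=(\id_Y\otimes f)(\coev_Y\otimes\id_L)$ for a morphism $f:Y^*\otimes L\to X$. Lemma \ref{lem:snake} then says that
\[
m(f\otimes\id_Y)=(\ev_Y\otimes\id_L)(\id_{Y^*}\otimes c_{L,Y}).
\]
Let $g\in\operatorname{End}(Y)$. By naturality and the hexagon axiom,
\begin{align*}
m\,c_{X,Y}^{-1}(g\otimes\id)e_n
&=m(f\otimes\id_Y)\,c_{Y^*\otimes L,Y}^{-1}\,(g\otimes\id)(\coev_Y\otimes\id_L)\\
&=\bigl(\ev_Y\,c_{Y^*,Y}^{-1}(g\otimes\id)\coev_Y\bigr)\id_L .
\end{align*}
By \eqref{eq:curl} this is $\tr(\theta_Yg)\id_L$. For $g=S^{-2}$, formula \eqref{eq:S2} gives the value $q^n\dim B^n$. Summing over $n$ proves the formula. Finally, $\dim B>0$ by pseudo-unitarity.
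\end{proof}

\subsection{Twisted traces}
\begin{definition}
A twisted trace of degree $n\geq1$ is a morphism $\tau:V^{\otimes n}\to U$ which factors through $B^n$ and satisfies $\tau\circ q\delta_n=\tau$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $V$ be a nonzero object of a pseudo-unitary braided fusion category, with $\theta_V=q\id$ and $\B(V)$ finite. Then $\Phi$ is invertible, and every twisted trace is zero. Equivalently to the last assertion, for every $n\geq1$, every object $U$ and every quotient $M$ of the $\mathbb B_n$-module $\Hom(U,V^{\otimes n})$,
\begin{equation}\label{eq:criterion}
M=\ker\Omega_n+(1-q\delta_n)M .
\end{equation}
\end{theorem}
\begin{proof}
The object $V$ is primitive, $S\kappa=-q$ on $V$, and $S\kappa\,m=mc(S\kappa\otimes S\kappa)$. Expanding $\Delta m$ on $V\otimes B$ therefore gives
\begin{equation}\label{eq:rec}
\Phi\,m=(m-q\,m\,c_{V,B})(\id_V\otimes\Phi).
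\end{equation}
Hence $\ker\Phi$ is a graded left ideal. Suppose it is nonzero, and let $Y\subseteq B^n$ be its nonzero component of largest degree. Then $V\cdot Y=0$, so $B^j\cdot Y=0$ for all $j>0$. If $n<N$, Lemma \ref{lem:snake} gives $c_{L,Y}=0$, which is absurd. So $Y\subseteq L$, contrary to Lemma \ref{lem:top}. Thus $\Phi$ is invertible.

By \eqref{eq:rec}, $\Phi(B^n)$ lies in the image of $(1-q\delta_n)V^{\otimes n}$ in $B^n$. That image is therefore all of $B^n$, which says that twisted traces vanish. Since $\Hom(U,-)$ is exact, it also gives \eqref{eq:criterion} for $M=\Hom(U,V^{\otimes n})$. The equality passes to quotients.
\end{proof}

\section{Braid group representations of low degree}\label{sec4}
\subsection{Degrees at most three}
\begin{proposition}\label{prop:two}
We have $q\neq1$. If $q\neq-1$, then $q^{-1}$ is not an eigenvalue of $c_{V,V}$.
\end{proposition}
\begin{proof}
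Apply \eqref{eq:criterion} with $n=1$, and then with $n=2$ to the $q^{-1}$-eigenspace of $c_1$.
\end{proof}

\begin{proposition}\label{prop:three}
Let $M$ be a quotient of $\Hom(U,V^{\otimes3})$ on which $\theta=1$. Write $\delta=\delta_3$ and $w=w_3$, so that $(q\delta)^3=1$ on $M$.
\begin{itemize}
\item[(1)] If $q^3\neq1$, then $\dim\ker(1-q\delta)\leq\dim R_1$.
\item[(2)] If $q^3=1$ and $M$ is unitary, then
\[
\dim\ker(1-q\delta)\leq\dim\ker(1-w)-\dim\ker(1-\delta)+2\dim(R_1\cap R_2).
\]
\end{itemize}
\end{proposition}
\begin{proof}
Put $K=\ker\Omega_3$. By Theorem \ref{thm:main}, $K$ maps onto $M/(1-q\delta)M$. Since $\delta R_2=R_1$, the spaces $R_1$ and $R_2$ have the same image there.

(1) Here $w^2=q^{-3}\neq1$, so $K=R_1+R_2$ by Lemma \ref{lem:solomon}.

(2) Here $w^2=1$. The element $t=c_1c_2$ is conjugate to $\delta$ and satisfies $t^3=1$. Let $M_\pm$ be the eigenspaces of $w$, and put $i=\dim(R_1\cap R_2)$. From $c_1=t^{-1}w$ and $c_2=wt^{-1}$ we get
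\[
\Omega_3u=(1+w)(1+t+t^2)u\qquad(u\in M_+).
\]
By unitarity, the rank of this map is the rank of $1+w$ on $\ker(1-t)$. As $\ker(1-t)\cap M_-=R_1\cap R_2$, it follows that
\[
\dim(K\cap M_+)=\dim M_+-\dim\ker(1-t)+i .
\]
Lemma \ref{lem:solomon} gives $K=R_1+R_2+(K\cap M_+)$. The subspace $(1+w)R_1$ lies in both $R_1+R_2$ and $K\cap M_+$, and has dimension $\dim R_1-i$. So the image of $K$ in $M/(1-q\delta)M$ has dimension at most $\dim(K\cap M_+)+i$.
\end{proof}

\subsection{Degree four}
On $\Hom(\one,V^{\otimes4})$, the monodromy of the first strand around the other three is a scalar:
\begin{equation}\label{eq:sphere}
c_1c_2c_3^2c_2c_1=q^{-2}.
\end{equation}

\begin{proposition}\label{prop:four}
Let $M$ be a quotient of $\Hom(\one,V^{\otimes4})$ on which $c_1=c_3$. Put $s=qc_1c_2c_1$. Then $s^2=1$, and the following hold.
\begin{itemize}
\item[(1)] If $q^2\neq-1$, then $M=R_1+(1-s)M$.
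\item[(2)] If $q^2=-1$ and $R_1=0$, then $\dim\ker(1-s)\leq\dim\ker(1+c_2c_1)$.
\end{itemize}
\end{proposition}
\begin{proof}
On $M$ we have $q\delta_4=s$, and \eqref{eq:sphere} gives $s^2=1$. Moreover $w_3=q^{-1}s$ and $w_4=w_3^2=q^{-2}$.

(1) By Lemma \ref{lem:solomon}, $\ker\Omega_4$ is the sum of the $\ker\Omega_J$ with $J$ proper. Since $c_1=c_3$ is semisimple, this sum is $\ker\Omega_3$. If $u\in\ker\Omega_3$, then $(q^{-1}s-1)u\in R_1+R_2$ by the same lemma. As $q\neq1$ and $R_2=sR_1$, we obtain $u\in R_1+(1-s)M$. Now apply \eqref{eq:criterion}.

(2) The operator $w_3-1$ is invertible and $R_1=R_2=0$, so $\Omega_3$ is invertible. Also
\[
\Omega_4=(1+c_3+c_2c_3+c_1c_2c_3)\,\Omega_3=(1+c_1)(1+c_2c_1)\,\Omega_3 .
\]
Hence $\dim\ker\Omega_4=\dim\ker(1+c_2c_1)$, and \eqref{eq:criterion} applies again.
\end{proof}

\begin{corollary}\label{cor:rigid}
If $q^2\neq-1$, then every irreducible quotient $M$ of $\Hom(\one,V^{\otimes4})$ on which $c_1=c_3$ has dimension at most $3$.
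\end{corollary}
\begin{proof}
Put $n=\dim M$, $a=\dim\ker(1-s)$ and $r=\dim R_1$, so that $a\leq r$. The operators $c_1c_2$, $c_1$ and $s$ form an irreducible triple with scalar product. By the inequality of Scott and Katz \cite[Theorem 1.1.2]{Kat96}, the dimensions of their centralizers add up to at most $n^2+2$. As $(c_1c_2)^3$ is a scalar, these dimensions are at least $n^2/3$, $r^2+(n-r)$ and $a^2+(n-a)^2$. Thus
\[
(r^2-a^2)+3(a-n/3)^2+(n-r)\leq2 .
\]
If $n\geq4$, this forces $r\geq n-2\geq2$ and then $a=r$. None of $r=n-2,\,n-1,\,n$ then satisfies the inequality.
\end{proof}

\subsection{Self-dual objects}
Let $V$ be simple and self-dual, with nonzero pairing $\ev:V\otimes V\to\one$. Then $\ev\circ c=\nu q^{-1}\ev$, where $\nu=\pm1$ is the Frobenius-Schur indicator. We call $V$ \emph{orthogonal} if $\nu=1$ and \emph{symplectic} if $\nu=-1$. Put $\tau_0=\ev\otimes\ev$ and $\tau_1=\ev(\id\otimes\ev\otimes\id)$. By naturality,
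\begin{equation}\label{eq:caps}
\tau_0c_1=\tau_0c_3=\nu q^{-1}\tau_0,\qquad\tau_0c_2c_1=\tau_0c_2c_3=\tau_1 .
\end{equation}
The elements $c_1c_3^{-1}$ and $c_2c_1c_3^{-1}c_2^{-1}$ generate a normal subgroup $\mathbb K$ of $\mathbb B_4$ \cite{GL69}. By \eqref{eq:caps}, $\mathbb K$ fixes $\tau_0$.

\begin{theorem}\label{thm:selfdual}
Let $V$ be a self-dual simple object of a pseudo-unitary braided fusion category, with twist $q$ and finite Nichols algebra.
\begin{itemize}
\item[(1)] If $V$ is orthogonal, then $q=-1$.
\item[(2)] If $V$ is symplectic, then either $q^2=-1$, or $q=-1$ and $c_{V,V}^2=\id$. In the second case $V$ is an odd object of a super-Tannakian subcategory, and $\B(V)$ is an exterior algebra.
\end{itemize}
\end{theorem}
\begin{proof}
(1) follows from Proposition \ref{prop:two}, since $q^{-1}$ is an eigenvalue of $c$.

(2) Suppose $q^2\neq-1$. The dual $M$ of the right module generated by $\tau_0$ is a quotient of $\Hom(\one,V^{\otimes4})$ on which $c_1=c_3$. By \eqref{eq:caps}, $\tau_0s=-\tau_1$, and so $\tau_1s=-\tau_0$. Therefore
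\[
\tau_1c_1s=\tau_1sc_2=-\tau_0c_2=-\tau_1c_1^{-1}.
\]
It follows that $\tau=\tau_1(c_1-c_1^{-1})$ satisfies $\tau s=\tau$. It also vanishes on $R_1$. Proposition \ref{prop:four}(1) gives $\tau=0$. The pairing $\tau_1$ of $V^{\otimes2}$ with itself is nondegenerate, so $c=c^{-1}$. Then $q^{-2}=1$, and hence $q=-1$. The last assertion follows from Deligne's theorem \cite[Section 9.9]{EGNO15}, applied to the symmetric fusion category generated by $V$.
\end{proof}

\begin{example}\rm
Suppose that all simple objects of $\Z$ are self-dual and that no twist is $-1$ or $\pm\sqrt{-1}$. Then no nonzero object of $\Z$ has finite Nichols algebra. This applies to the center of the Haagerup fusion category, whose twists are $39$th roots of unity \cite{EG11}. The case $q^2=-1$ of the theorem does occur: a semion $V$ has $\B(V)=\bigoplus_{n=0}^3V^{\otimes n}$.
\end{example}

\section{Applications to finite integral tensor categories}\label{sec5}
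Let $G$ be a finite group, let $\omega$ be a $3$-cocycle on $G$ with values in $\mathbb C^\times$, and let $\Z(G,\omega)$ be the center of $\Vect_G^\omega$.

\subsection{Restrictions on the support}
An object of $\Z(G,\omega)$ is a graded space $V=\bigoplus_xV_x$ with a twisted action of $G$, and $\theta$ acts on $V_x$ by $x$. We use the following standard facts.
\begin{itemize}
\item The braiding maps $V_x\otimes V_y$ onto $V_{xyx^{-1}}\otimes V_x$. So $\mathbb B_n$ permutes the homogeneous summands of $V^{\otimes n}$ by the Hurwitz action. It acts through a finite group \cite{ERW08}, hence unitarily.
\item The space underlying $V^{\otimes n}$ is $\Hom(U,V^{\otimes n})$ for a suitable $U$. So Theorem \ref{thm:main} applies to its direct summands as a $\mathbb B_n$-module.
\item For $H\leq G$, the space $\bigoplus_{x\in H}V_x$ is an object of $\Z(H,\omega)$. If $\B(V)$ is finite, so are the Nichols algebras of its subobjects.
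\item If $H=\langle x\rangle$ has order $k$, the simple objects of $\Z(H,\omega)$ are invertible. Those of degree $x$ differ by characters of $H$, and so are determined by their twists. These twists are $k^2$-th roots of unity.
\end{itemize}

\begin{lemma}\label{lem:RH}
Let $\mathbb B_3$ act transitively on $n$ points, with $w_3^2$ acting trivially and with $w_3$ and $\delta_3$ having no fixed points. Then $c_1$ has at most $n/6+2$ cycles.
\end{lemma}
\begin{proof}
The permutations $w_3$, $\delta_3$ and $c_1$ define a cover of the sphere with three branch points. If it has genus $g$ and $c_1$ has $t$ cycles, then $2-2g=n/2+n/3+t-n$.
\end{proof}

\begin{theorem}\label{thm:support}
Let $V$ be a simple object of $\Z(G,\omega)$ with support $X$, twist $q$ and finite Nichols algebra.
\begin{itemize}
\item[(1)] If $x,y,z\in X$ and $xyz=1$, then $H=\langle x,y,z\rangle$ satisfies $[H:Z(H)]\leq12$.
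\item[(2)] If $x,x^{-1}\in X$ and $x^2\neq1$, then $q=-1$ and $x$ has even order.
\item[(3)] If $X$ consists of involutions, then its elements cannot generate a dihedral subgroup of order $2k$ with $k\geq5$ odd.
\end{itemize}
\end{theorem}
\begin{proof}
(1) We may assume that $H$ is not abelian. Let $\mathcal O$ be the Hurwitz orbit of $(x,y,z)$, of size $n$. Let $M\subseteq V^{\otimes3}$ be the sum of the corresponding summands, each of dimension $\rho$. Since the product is $1$, we have $\theta=1$ on $M$, and $w_3^2$ acts trivially on $\mathcal O$. A triple fixed by $\delta_3$ or $w_3$ has equal first and last entries, and so generates a cyclic group. Hence neither has a fixed point on $\mathcal O$, and $\dim\ker(1-q\delta_3)=\rho n/3$.

If $q^3\neq1$, note that each cycle of $c_1$ contributes at most $\rho$ to $\dim R_1$. Proposition \ref{prop:three}(1) and Lemma \ref{lem:RH} give $n/3\leq n/6+2$. If $q^3=1$, note that $\dim(R_1\cap R_2)\leq\rho$ by transitivity. Proposition \ref{prop:three}(2) gives $n/3\leq n/2-n/3+2$. In both cases $n\leq12$.

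Finally, $c_1^2$ and $c_2^2$ act on $(x,y,z)$ as simultaneous conjugation by $z^{-1}$ and $x^{-1}$. Braids commute with simultaneous conjugation. So $\mathcal O$ contains all $[H:Z(H)]$ conjugates of the triple under $H$.

(2) In $\Z(\langle x\rangle,\omega)$ choose an invertible subobject $A\subseteq V_x$. Its dual has degree $x^{-1}$ and twist $q$, so it embeds in $V_{x^{-1}}$. On $\Hom(\one,(A\oplus A^*)^{\otimes2})$ the braiding exchanges two lines and has square $q^{-2}$. It therefore has the eigenvalue $q^{-1}$, and Proposition \ref{prop:two} gives $q=-1$. So $x$ has even order.

(3) Let $H$ be such a subgroup. Choose a simple subobject $W$ of the restriction of $V$ to $H$, supported on the reflections. Its homogeneous components are lines, and $q^4=1$. The two simple objects with this support have opposite twists, so $W$ is self-dual.

Label the reflections by $\mathbb Z/k$. Consider the quadruples $(r_1,\dots,r_4)$ with product $1$ that generate $H$. Their conjugacy classes are parametrized by the set $\mathcal O$ of primitive vectors $(u,v)=(r_1-r_2,r_2-r_3)$ in $(\mathbb Z/k)^2$, taken up to sign. Both $c_1$ and $c_3$ act by $(u,v)\mapsto(u,u+v)$, and $c_2$ acts by $(u,v)\mapsto(u-v,v)$. This is the usual transitive action of $\PSL_2(\mathbb Z)$. As $k\geq5$, we have $n=|\mathcal O|\geq12$, and the elements of order $2$ and $3$ have no fixed points.

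Since $H$ has trivial center, each point of $\mathcal O$ contributes one line to $\Hom(\one,W^{\otimes4})$. Let $M$ be the sum of these lines. The group $\mathbb K$ preserves each of them. It fixes $\tau_0$, which is nonzero on the line of a quadruple $(x,x,y,y)$. So $\mathbb K$ acts trivially on that line, and by normality on all of $M$. Thus Proposition \ref{prop:four} applies, with $\dim\ker(1-s)=n/2$.

If $q=-1$, we get $n/2\leq\dim R_1\leq n/6+2$, which is false. If $q^2=-1$, then $c^2=-\theta$ on $W\otimes W$. All degrees in $W\otimes W$ have odd order, so $\theta$ has odd order there and $R_1=0$. We get $n/2\leq\dim\ker(1+c_2c_1)\leq n/3$, which is also false.
\end{proof}

\subsection{The groups $\PSL_2(\ell)$}
\begin{theorem}\label{thm:psl2}
Let $G=\PSL_2(\ell)$, where $\ell\geq4$ is a power of a prime $p$. For every $\omega$, no nonzero object of $\Z(G,\omega)$ has finite Nichols algebra.
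\end{theorem}
\begin{proof}
Suppose that $V$ is a simple object with finite Nichols algebra, with twist $q$ and support $X\ni x$. Then $x\neq1$, because $q\neq1$. We use Dickson's list of the subgroups of $G$.

\emph{Case 1: $x$ is semisimple of order at least $3$.} Then $x$ is conjugate to $x^{-1}$, so its order is even by Theorem \ref{thm:support}(2). A lift of $x$ has trace $t\neq0,\pm1,\pm2$. By \cite[Theorem 1]{Mac69}, there are $A_1,A_2,A_3\in\SL_2(\ell)$ of trace $t$ with product $1$. Their images lie in $X$ and generate a subgroup $H$. Since
\[
\tr[A_1,A_2]-2=-(t-2)^2(t+1)\neq0,
\]
they have no common eigenvector over $\overline{\mathbb F}_\ell$. As the generators have order at least $4$, $H$ is neither dihedral nor $A_4$. So $H$ has trivial center and order greater than $12$, contrary to Theorem \ref{thm:support}(1).

\emph{Case 2: $x$ is unipotent and $p\geq5$.} The level two congruence subgroup of $\PSL_2(\mathbb Z)$ is generated by three conjugates of $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ with product $1$. Their images generate $\PSL_2(p)$. After applying an automorphism of $G$, they lie in $X$. This contradicts Theorem \ref{thm:support}(1).

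\emph{Case 3: $x$ is unipotent and $\ell=3^f$.} If $f$ is even, then $x$ is conjugate to $x^{-1}$ and Theorem \ref{thm:support}(2) applies. Let $f\geq3$ be odd, and let $U=C_G(x)$, a group of order $\ell$. Both $\dim V_x$ and the order of $q$ are powers of $3$.

A sum of invertible objects has the Nichols algebra of a diagonal braiding, whose Dynkin diagram records the twists and the monodromies. By \cite{Hec09}, if this algebra is finite and no vertex is labelled $-1$, the diagram is a forest. If $\dim V_x\geq3$, restriction to $\langle x\rangle$ gives a triangle. So the $V_y$ with $y\in X\cap U$ are $(\ell-1)/2$ invertible objects of $\Z(U,\omega)$. At least $(\ell-1)/4$ of them have trivial mutual monodromy. Each has monodromy $q^2\neq1$ with itself, so they generate a group of order at least $3^{(\ell-1)/4}>\ell^2$. But $\Z(U,\omega)$ has dimension $\ell^2$.

\emph{Case 4: $x$ is an involution and $\ell\neq7$.} If $\ell\neq5$, one of $\ell\pm1$ has an odd divisor $k\geq5$, and $G$ contains a dihedral group of order $2k$. If $\ell=5$, it contains one of order $10$. All involutions are conjugate, so Theorem \ref{thm:support}(3) applies.

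\emph{Case 5: $x$ is an involution and $\ell=7$.} Here $q^4=1$. Let $g$ have order $7$. It is conjugate to $g^2$, so $\omega$ is trivial on $\langle g\rangle$. By the character table, there are $\frac{21^3}{168}(1+\frac19-\frac29)=49$ triples in $X$ with product $g$. They form seven free $\langle g\rangle$-orbits. The fixed space $M$ of $\theta$ on their span is thus a sum of seven spaces of dimension $\rho=(\dim V_x)^3$, which $\mathbb B_3$ permutes.

Since $g$ is not conjugate to $g^{-1}$, the product of the first two entries of a triple has order $3$ or $4$. So $c_1$ has two cycles on the seven spaces, of lengths $3$ and $4$. A $3$-cycle and an involution generate a group with only one orbit of size greater than $2$, and that orbit has size at most $6$. Hence $\delta_3$ has two cycles of length $3$. Proposition \ref{prop:three}(1) now gives $2\rho\leq\dim R_1$. This forces $c_1^3=-1$ on the first cycle and $c_1^4=1$ on the second.

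Over a subgroup $S_3$ generated by two involutions, the part of $V$ supported on the reflections is $W\otimes\mathbb C^d$, with $W$ simple and $d=\dim V_x$. There $c^3$ acts by the flip on $\mathbb C^d\otimes\mathbb C^d$. So $d=1$ and $\rho=1$. Then $\det c_1=\pm1$ and $\det\delta_3=1$ on $M$. From $(q\delta_3)^3=1$ we get $q^{21}=1$, hence $q=1$, a contradiction.
\end{proof}

\subsection{Groups of Lie type}
\begin{theorem}\label{thm:lie}
For every $r$ there is $p_0$ with the following property. Let $G$ be a finite simple group of Lie type in characteristic $p\geq p_0$, whose algebraic group has rank at most $r$. For every $\omega$, no nonzero object of $\Z(G,\omega)$ has finite Nichols algebra.
\end{theorem}
\begin{proof}
Write $G=\mathbf G^F/Z(\mathbf G^F)$, with $\mathbf G$ simple, simply connected and defined over $\mathbb F_\ell$. Let $\mathbf G$ have rank $k$, dimension $D$, Coxeter number $h$ and Weyl group $W$. By Theorem \ref{thm:psl2} we may assume $k\geq2$, so that $h\geq3$ and $D>3k$. Implied constants depend only on $r$, and $p$ is large. Suppose that $V$ is simple with finite Nichols algebra, with twist $q$ and support $X\ni x$. Again $x\neq1$.

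\emph{Step 1: $\omega$ is trivial on every $p$-subgroup.} Filter a Sylow $p$-subgroup $U$ by the height of roots. Let $\lambda$ generate $\mathbb F_p^\times$, and let $t\in\mathbf G^F$ be the value at $\lambda$ of the sum of the positive coroots. It acts on the layer of height $i$ by $\lambda^{2i}$. By the Lyndon-Hochschild-Serre spectral sequence, its eigenvalues on $H^3(U,\mathbb F_p)$ are of the form $\lambda^{-j}$ with $0<j<6h$. None of them is $1$. This group maps onto the $p$-torsion of the $p$-group $H^3(U,\mathbb C^\times)$, so $t$ fixes no nonzero class in the latter. But $t$ fixes $\omega|_U$.

\emph{Step 2: $x$ is not unipotent.} Otherwise $x$ has order $p$ and lies in a homomorphic image of $\SL_2(\ell)$ \cite{PST00}. So $x^a\in X$ for every nonzero square $a\in\mathbb F_p$. Choose three distinct nonzero squares $a_1,a_2,a_3$ with sum $0$. Over $\langle x\rangle$, choose lines in the spaces $V_{x^{a_i}}$. By Step 1, $q$ has order $p$, and the monodromy of two of these lines is $q^{a_i/a_j+a_j/a_i}$. It is trivial for at most one pair, since $a_i^2=a_j^2$ is impossible for $i\neq j$. On the sum of the six products of the three lines, we thus have $\dim R_1\leq1$ and $\dim\ker(1-q\delta_3)=2$. This contradicts Proposition \ref{prop:three}(1).

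\emph{Step 3: $x$ lies in no proper parabolic subgroup.} Suppose it does, and let $Q$ be the unipotent radical. The semisimple part $x_s\neq1$ acts nontrivially on $Q$, because $C_G(Q)\leq Q$ \cite[Corollary 3.1.4]{GLS98}. Put $K=\langle x\rangle[Q,x_s]$. By coprime action $[Q,x_s,x_s]=[Q,x_s]$. So $K$ is generated by the class $x^K$, it is solvable but not nilpotent, and $|x^K|$ is a power of $p$ greater than $1$.

The group $K$ has a normal Sylow $p$-subgroup, with quotient $C\cong\langle x_s\rangle$. By Step 1, $\omega|_K$ is inflated from $C$. It becomes trivial on $\widetilde K=K\times_C\widetilde C$, where $\widetilde C$ is cyclic of order $|C|^2$. Lift $x$ to an element of $\widetilde K$ that projects to a generator of $\widetilde C$. Its class generates $\widetilde K$ and maps bijectively onto $x^K$. Hence $\bigoplus_{y\in x^K}V_y$ becomes an ordinary Yetter-Drinfeld module over $\widetilde K$, with equivalent braid group representations.

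By \cite[Theorem 1.2]{AHV}, if a Yetter-Drinfeld module over a solvable non-nilpotent finite group has finite-dimensional Nichols algebra, and its support is a generating conjugacy class, then that class has at most $7$ elements. This is a contradiction.

\emph{Step 4: conclusion.} By Step 3 and the Borel-Tits theorem, $x$ centralizes no nontrivial $p$-element. So a lift $\tilde x\in\mathbf G^F$ is regular semisimple, with centralizer a maximal torus $\mathbf T$. For an irreducible character $\chi$, the value $\chi(x)$ is a sum of at most $|W|$ terms of absolute value at most $|W|^{1/2}$ \cite[Sections 6 and 7]{DL76}. Moreover $\sum_{\chi\neq1}\chi(1)^{-1}\to0$ as $\ell\to\infty$, because $1>2/h$ \cite[Theorem 1.1]{LS05}. The number of pairs $(y,z)\in X^2$ with $xyz=1$ is therefore
\[
\frac{|X|^2}{|G|}\sum_\chi\frac{\chi(x)^3}{\chi(1)}\gg\ell^{D-2k}.
\]
By Theorem \ref{thm:support}(1), every such pair gives a group $H=\langle x,y,z\rangle$ with $[H:Z(H)]\leq12$. Put $j=12!\,|Z(\mathbf G^F)|$. Then $\tilde x^j$ commutes with the lifts of $y$.

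Suppose that $\tilde x^j$ is not central. Its centralizer $\mathbf C$ is connected reductive of rank $k$. The roots outside a proper closed subsystem span the whole space, so $\dim\mathbf C\leq D-2k$. The lifts of the possible $y$ lie in $O(1)$ classes of $\mathbf C$, each of dimension $\dim\mathbf C-k$. So there are only $O(\ell^{D-3k})$ pairs.

Suppose that $\tilde x^j$ is central. By Schur's theorem the preimage $\widetilde H$ of $H$ has bounded order, which is prime to $p$. Since $H^1(\widetilde H,\operatorname{Lie}\mathbf G)=0$, the $\mathbf G$-orbits on $\Hom(\widetilde H,\mathbf G)$ are its connected components. Their number is bounded independently of $p$, as this scheme is of finite type over $\mathbb Z$. So the lifted triples with first entry $\tilde x$ lie in $O(1)$ orbits of $\mathbf T$, and there are only $O(\ell^k)$ pairs.

As $D>3k$, both bounds contradict the count above.
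\end{proof}

\begin{corollary}\label{cor:final}
Let $G$ be as in Theorem \ref{thm:psl2} or Theorem \ref{thm:lie}. Let $\C$ be a finite tensor category with the Chevalley property such that $\C_0$ is Morita equivalent to $\Vect_G^\omega$ for some $\omega$. Then $\C$ is semisimple. In particular, every finite pointed tensor category whose group of invertible objects is $G$ is equivalent to some $\Vect_G^\omega$.
\end{corollary}
\begin{proof}
Morita equivalence preserves integrality \cite[Theorem 8.35]{ENO05} and the center. Reversing the braiding of $\Z(G,\omega)$ replaces $\omega$ by $\omega^{-1}$. Now apply Lemma \ref{lem:reduction}.
\end{proof}

\subsection{Some remarks}\label{sub:remarks}
\begin{itemize}
\item[(1)] Theorem \ref{thm:main} is a necessary condition, and we do not know whether it is sufficient. By \eqref{eq:twist}, $(q\delta_n)^n=\theta$, so the condition concerns only the constituents of $V^{\otimes n}$ with trivial twist. The first degree in which these occur can be large.
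\item[(2)] We have not classified the orthogonal objects of twist $-1$, which include the generators of the Fomin-Kirillov algebras, or the symplectic objects of twist $\pm\sqrt{-1}$. For the former, Corollary \ref{cor:rigid} restricts the braiding.
\item[(3)] Theorem \ref{thm:support} holds for all finite groups and all associators. It does not exclude classes of $3$-transpositions. These must be handled by other means before Corollary \ref{cor:final} can be extended to all non-abelian finite simple groups.
\end{itemize}

\end{document}
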